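\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\gk}{\mathfrak{k}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sI}{\sqrt{-1}}
\newcommand{\Wh}{\mathrm{Wh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newtheorem*{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Archimedean zeta integrals for $GL(n+1)\times GL(n)$}
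\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be $\bR$ or $\bC$. For every $n$ and every pair of irreducible generic representations of $GL(n+1,F)$ and $GL(n,F)$, and more generally for every pair of standard modules, we write down $K$-finite Whittaker functions whose zeta integral is the $L$-factor. They are obtained from the minimal $K$-types by a differential operator that depends only on the discrete parameters, and we prove that its order is the least possible. An appendix treats $GL(n)\times GL(n)$, and shows that $K$-finite test vectors do not exist when the ranks differ by more than one.
\end{abstract}

\maketitle

\section*{Introduction}

Exact formulas for automorphic $L$-functions require, at each archimedean place, Whittaker functions whose zeta integral can be evaluated. For class one representations, Stade \cite{S1} proved that the spherical vectors give the $L$-factor for $GL(n+1)\times GL(n)$. For other representations the obvious candidates lie in the minimal $K$-types. Their zeta integral vanishes, however, unless the two $K$-types interlace, and one must then pass to other $K$-types by differential operators. Hirano, Ishii and Miyazaki \cite{HIM} found suitable operators for $GL(3)\times GL(2)$ case by case, and evaluated the integrals by Barnes' lemmas. We give one formula that covers all ranks and both fields.

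There are two parts and an appendix. In Part~\ref{part:1} we express the Whittaker functions at the minimal $K$-types as derivatives of the class one Whittaker function. In Part~\ref{part:2} we use these expressions to reduce the zeta integrals to Stade's formula and a computation with one nilpotent matrix.

By a \emph{standard} representation we mean a generalized principal series representation that is irreducible or is induced in the Langlands order. Every irreducible generic representation is standard, and every Langlands parameter belongs to a standard representation. A Whittaker function has \emph{order} $\leq m$ if it is a sum of derivatives of order $\leq m$ of functions in the minimal $K$-type. For standard representations $\Pi$ of $GL(n+1,F)$ and $\Pi'$ of $GL(n,F)$, let $\lambda\in\bZ^{n+1}$ and $\mu\in\bZ^n$ be the highest weights of the minimal $K$-types of $\Pi$ and of the contragredient of $\Pi'$. (For orthogonal groups we use Weyl's partitions as highest weights.) Put
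\[
a_q=\#\{i\mid\lambda_i\geq q\},\quad b_q=\#\{j\mid\mu_j\geq q\},\quad
\gd=\sum_{q\in\bZ}\frac{(a_q-b_q)(a_q-b_q-1)}{2}.
\]
Thus $\gd\geq0$, with equality exactly when $\lambda_1\geq\mu_1\geq\lambda_2\geq\dots\geq\mu_n\geq\lambda_{n+1}$.

\begin{mainthm}
Let $F$ be $\bR$ or $\bC$, let $n\geq1$, and let $\Pi$, $\Pi'$ be standard representations of $GL(n+1,F)$, $GL(n,F)$.

\noindent (1) For every non-zero Whittaker function $W'$ in the minimal $K$-type of $\Pi'$, formula \eqref{eq:test} gives a $K$-finite Whittaker function $W$ for $\Pi$, of order $\leq\gd$, such that
\[
Z(s,W,W')=L(s,\Pi\times\Pi').
\]
The differential operator in \eqref{eq:test} does not depend on the continuous parameters of $\Pi$ and $\Pi'$.

\noindent (2) If $W$ and $W'$ are any Whittaker functions of orders $\leq m$ and $\leq m'$, then $Z(s,W,W')/L(s,\Pi\times\Pi')$ is a polynomial of degree $\leq m+m'-\gd$. In particular the integral vanishes for $m+m'<\gd$, so the order in (1) is optimal.
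\end{mainthm}

Theorem~\ref{thm:main} is the precise form of this result. Proposition~\ref{prop:lead} gives the top coefficient in (2), and so determines all test vectors of least order.

The case $n=1$ of the identity in (1) is due to Jacquet--Langlands and Popa \cite{Po}, and the case $n=2$ is the main theorem of \cite{HIM}, where the identity is predicted for all $n$. In higher rank, explicit test vectors were obtained by Ishii and Miyazaki \cite{IM} for principal series with $\gd=0$, and by Humphries \cite{Hu} for spherical $\Pi'$. Further formulas for Whittaker functions are given by Chen and Cheng \cite{CC}. For irreducible representations, Jacquet \cite[Theorem 2.7]{J2} wrote the $L$-factor as a finite sum of $K$-finite integrals. One can merge such a sum into one term by moving operators from $W'$ to $W$, but this gives neither a formula nor a bound for the order. We do not use that theorem.

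Several of our tools have precedents. The unipotent radical is used in \cite{HIM} to multiply a Whittaker function by monomials, and Lemma~\ref{lem:minor} extends this device. Lemma~\ref{lem:height} rests on Kostant's filtration \cite{Ko}, and the operators $Y_r$ in \S\ref{ss:shift} are those of Arakawa and Suzuki \cite{AS}. Shifts of parameters were applied to Rankin--Selberg functionals by Li, Liu and Sun \cite{LLS} and by Ditlevsen and Frahm \cite{DF}. The idea that such a functional is governed by a single coadjoint orbit of the smaller group is central to Nelson and Venkatesh \cite{NV}.

The appendix deals with the remaining pairs of ranks. For $GL(n)\times GL(n)$ we obtain a single $K$-finite test vector of least order, which answers the archimedean strong test vector problem of \cite{HJ} with $K$-finite data. In that case we locate the vector in an explicit finite list, but do not single it out. For $GL(n)\times GL(m)$ with $m\leq n-2$ we prove that no $K$-finite test vector exists, as expected in \cite[\S1.3]{HJ}.

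\part{Whittaker functions}\label{part:1}

\section{Basic objects}

\subsection{Notation}
Put $c_F=[F:\bR]$, $|t|_F=|t|^{c_F}$ and $\psi_F(t)=\exp(2\pi\sI\tr_{F/\bR}t)$. We write
\[
\Gamma_\bR(s)=\pi^{-s/2}\Gamma(s/2),\qquad \Gamma_\bC(s)=2(2\pi)^{-s}\Gamma(s),
\]
and $(z)_m=z(z+1)\cdots(z+m-1)$. For any integer $x$, put $x_+=\max\{x,0\}$ and $\binom x2=x(x-1)/2$. We fix $\varepsilon\in\{\pm1\}$ and put $\varpi=2\pi\varepsilon\sI$.

Let $V_n=\bC^n$ be the space of column vectors, with standard basis $e_i$ and dual basis of row vectors $e_i^*$. Exterior powers of $V_n^*$ and $V_n$ are paired by the determinant. A matrix acts on $\Lambda^aV_n$ by acting on every factor, and $e_J$ ($\#J=a$) denotes the standard basis of $\Lambda^aV_n$. Put
\[
\eta_a=e_n^*\wedge e_{n-1}^*\wedge\dots\wedge e_{n-a+1}^*.
\]
Up to sign, the functions $\langle\eta_a,ge_J\rangle$ are the minors formed from the last $a$ rows of $g$. We call them the \emph{bottom minors}.

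\subsection{Groups and algebras}
Let $G_n=GL(n,F)$, let $N_n$ be its upper triangular unipotent subgroup, and let $K_n$ be $O(n)$ or $U(n)$. Let $\psi_\varepsilon$ be the character $x\mapsto\psi_F(\varepsilon\sum_i x_{i,i+1})$ of $N_n$. We denote by $C^\infty(N_n\backslash G_n;\psi_\varepsilon)$ the space of smooth functions with $W(xg)=\psi_\varepsilon(x)W(g)$ for $x\in N_n$, and by $R$ the right translation.

Let $\g_n$ and $\gk_n$ be the complexified Lie algebras of the real groups $G_n$ and $K_n$. Define $E_{ij},\widetilde E_{ij}\in\g_n$ by
\[
R(E_{ij})=\sum_kg_{ki}\frac{\partial}{\partial g_{kj}},\qquad
R(\widetilde E_{ij})=\sum_k\bar g_{ki}\frac{\partial}{\partial\bar g_{kj}}.
\]
They coincide when $F=\bR$. The $E_{ij}$ span a subalgebra $\gl_n\simeq\mathfrak{gl}(n,\bC)$, and the $E_{ij}-\widetilde E_{ji}$ span $\gk_n$. For $u\in U(\gl_n)$, let $\widetilde u$ be obtained by replacing each $E_{ij}$ with $\widetilde E_{ij}$.

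Let $\gp_n$ be the space of complex symmetric matrices of size $n$ if $F=\bR$, and of all complex matrices of size $n$ if $F=\bC$. Let $U^m(\g_n)$ be the usual filtration of $U(\g_n)$. The \emph{symbol} $[u]=[u]_m$ of $u\in U^m(\g_n)$ is the polynomial on $\gp_n$ obtained from the image of $u$ in $S^m(\g_n)$ by
\[
E_{ij}\mapsto X_{ji},\qquad\widetilde E_{ij}\mapsto X_{ij}.
\]
This identifies $S(\g_n/\gk_n)$ with $\bC[\gp_n]$, and $[\Ad(k)u](X)=[u](k^{-1}Xk)$ for $k\in K_n$. For $u\in U(\gl_n)$, the first substitution defines $[u](X)$ for every complex matrix $X$.

\subsection{Generalized principal series representations}
For $\nu\in\bC$, put $\chi_{(\nu,d)}(t)=(t/|t|)^d|t|_F^\nu$, where $d\in\{0,1\}$ if $F=\bR$ and $d\in\bZ$ if $F=\bC$. Let $D_{(\nu,\kappa)}$ be the essentially discrete series representation of $GL(2,\bR)$ of lowest weight $\kappa\geq2$ on which $t1_2$ ($t>0$) acts by $t^{2\nu}$. Let $\sigma=\sigma_1\boxtimes\dots\boxtimes\sigma_l$ be a product of such representations, with continuous parameter $\nu=(\nu_1,\dots,\nu_l)$, of a block diagonal subgroup $M$ of $G_n$. We denote by $\Pi_\sigma$ the smooth representation obtained by normalized induction from the block \emph{lower} triangular subgroup.

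The continuous $\psi_\varepsilon$-Whittaker functionals on $\Pi_\sigma$ form a line. It is spanned by the Jacquet integral, which is entire in $\nu$ in the compact picture \cite[Theorem 15.4.1]{Wa}. Let $f\mapsto W(f)$ be the corresponding map to $C^\infty(N_n\backslash G_n;\psi_\varepsilon)$, and let $\Wh(\Pi_\sigma,\psi_\varepsilon)$ be the image of the $K_n$-finite vectors. We call $\Pi_\sigma$ \emph{standard} if it is irreducible or if $\mathrm{Re}\,\nu_1\leq\dots\leq\mathrm{Re}\,\nu_l$. In this case $f\mapsto W(f)$ is injective (\cite[\S2]{J2}; see also \cite[\S2.2]{Hu}).

For $\lambda\in\bZ^n$ and $\alpha\in\bC^n$, let $I(\lambda,\alpha)$ be the principal series representation attached to the characters $t^{\lambda_i}|t|_F^{\alpha_i}$. Here $W(f)(g)$ is the continuation of $\int_{N_n}f(xg)\psi_{-\varepsilon}(x)\,dx$, taken with self-dual measures. Let $f_\alpha\in I(0,\alpha)$ be equal to $1$ on $K_n$. The class one Whittaker function
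\[
W_\alpha=\mathbf c(\alpha)W(f_\alpha),\qquad\mathbf c(\alpha)=\prod_{i<j}\Gamma_F(1+\alpha_j-\alpha_i),
\]
and its derivatives are entire and symmetric in $\alpha$ \cite{J1}.

\section{Differential operators on Whittaker functions}

\subsection{Multiplication by minors}
We say that $u\in U(\gl_n)$ has \emph{height} $h$ if $\Ad(\diag(t^{n-1},\dots,t,1))u=t^hu$ for $t>0$. Let $S$ be the matrix with $Se_i=e_{i+1}$ ($i<n$) and $Se_n=0$.

\begin{lem}\label{lem:height}
If $u\in U^m(\gl_n)$ has height $\geq m$ and $W\in C^\infty(N_n\backslash G_n;\psi_\varepsilon)$, then
\[
(R(u)W)(1_n)=(R(\widetilde u)W)(1_n)=[u]_m(\varpi S)\,W(1_n).
\]
\end{lem}
\begin{proof}
Expand $u$ in Poincar\'e--Birkhoff--Witt monomials $u_+u_-$, with $u_+$ a product of $E_{ij}$ ($i<j$) and $u_-$ a product of $E_{ij}$ ($i\geq j$). Each monomial has degree $\leq m$ and height $\geq m$. At $1_n$, a leftmost factor $E_{ij}$ or $\widetilde E_{ij}$ with $i<j$ acts by $\varpi$ if $j=i+1$, and by $0$ otherwise. Hence a monomial contributes only if $u_+$ is a product of factors $E_{i,i+1}$. Its height is then at most $\deg u_+$, which forces $\deg u_+=m$ and $u_-=1$. The same monomials, with the same values, make up $[u]_m(\varpi S)$.
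\end{proof}

For a row vector $x$ and $\omega\in\Lambda^aV_n$, let $\sK(x,\omega)\in U^{\binom a2}(\gl_n)$ be the symmetrization of the polynomial
\[
X\mapsto\varpi^{-\binom a2}\langle x\wedge xX\wedge\dots\wedge xX^{a-1},\omega\rangle.
\]

\begin{lem}\label{lem:minor}
Let $W\in C^\infty(N_n\backslash G_n;\psi_\varepsilon)$. At each $g\in G_n$ with last row $x$,
\[
(R(\sK(x,\omega))W)(g)=\langle\eta_a,g\omega\rangle W(g),\qquad
(R(\widetilde\sK(\bar x,\omega))W)(g)=\langle\eta_a,\bar g\omega\rangle W(g).
\]
\end{lem}
\begin{proof}
We have $\Ad(g)\sK(x,\omega)=\sK(xg^{-1},g\omega)$, and likewise for $\widetilde\sK$ with $\bar g$ on the right side. Replacing $W$ by $R(g)W$, we may assume $g=1_n$, $x=e_n^*$ and $\omega=e_J$. The element $\sK(e_n^*,e_J)$ has height $\sum_{j\in J}(n-j)\geq\binom a2$. Since $e_n^*S^i=e_{n-i}^*$, the assertion follows from Lemma~\ref{lem:height}.
\end{proof}

\subsection{Shift operators}\label{ss:shift}
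For $\omega\in\Lambda^aV_n$, put $\phi_\omega(g)=\langle e_a^*\wedge\dots\wedge e_1^*,g\omega\rangle$. Then $f\otimes\omega\mapsto f\phi_\omega$ is a surjective $G_n$-homomorphism
\begin{equation}\label{eq:mult}
I(\lambda,\alpha)\otimes\Lambda^aV_n\to I(\lambda+e_1+\dots+e_a,\alpha).
\end{equation}
We compute its effect on Whittaker functions. Put $p=\lambda+\alpha$, and define elements of $U(\gl_n)\otimes\mathrm{End}(V_n^{\otimes a})$ by
\begin{align*}
Y_r&=\sum_{i,j}E_{ij}\otimes(e_je_i^*)^{(r)}+\sum_{r'<r}1\otimes(r'\,r)+\frac{n-1}2\qquad(1\leq r\leq a),\\
Q&=\varpi^{-a(n-a)}\prod_{r=1}^a\prod_{j=a+1}^n(Y_r-p_j).
\end{align*}
Here $(r)$ indicates the action on the $r$-th factor, and $(r'\,r)$ exchanges two factors. Regard $\Lambda^aV_n$ as a direct summand of $V_n^{\otimes a}$. Write the component of $Q(1\otimes\omega)$ in $U(\gl_n)\otimes\Lambda^aV_n$ as $\sum_Ju_{J,\omega}\otimes e_J$, and put
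\[
(\cD_\omega W)(g)=\sum_J\langle\eta_a,ge_J\rangle\,(R(u_{J,\omega})W)(g).
\]
The symbol of $Y_r$ is $X^{(r)}$. Hence $u_{J,\omega}\in U^{a(n-a)}(\gl_n)$ and
\begin{equation}\label{eq:symbolD}
\sum_J[u_{J,\omega}](X)\,e_J=(\varpi^{-1}X)^{n-a}\omega.
\end{equation}

\begin{prop}\label{prop:shift}
For $f\in I(\lambda,\alpha)$ and $\omega\in\Lambda^aV_n$, we have $W(f\phi_\omega)=\cD_\omega W(f)$.
\end{prop}
\begin{proof}
Both sides are entire in $\alpha$ when $f|_{K_n}$ is fixed. We may therefore assume that $p_i-p_j\notin\bZ$ for $i\neq j$ and that the Jacquet integrals converge.

Write $I=I(\lambda,\alpha)$, and let $C_r$ be the action of $\sum E_{ij}E_{ji}$ on $I\otimes V_n^{\otimes r}$. Then $Y_r=\frac12(C_r-C_{r-1}-1)$, so the $Y_r$ commute with each other and with $G_n$. The representation $I\otimes V_n$ has a filtration with quotients $I(\lambda+e_i,\alpha)$, whose infinitesimal characters for $\gl_n$ are $p+e_i$. On these quotients $Y_1$ acts by the distinct scalars $p_i$, so the filtration splits. By iteration,
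\[
I\otimes V_n^{\otimes a}\simeq\bigoplus_{i_1,\dots,i_a}I(\lambda+e_{i_1}+\dots+e_{i_a},\alpha),
\]
and $Y_r$ acts by $p_{i_r}$ on each summand with distinct indices.

The kernel of \eqref{eq:mult} has a filtration with quotients $I(\lambda+\sum_{j\in J}e_j,\alpha)$, where $\#J=a$ and $J\neq\{1,\dots,a\}$. Comparing infinitesimal characters, we see that it lies in the sum of the summands with distinct indices and some $i_r>a$. These are annihilated by $Q$. Thus $f\otimes\omega\mapsto(\cD_\omega W(f))(1_n)$ factors through \eqref{eq:mult}. It is a continuous Whittaker functional, because $\eta_a$ is $N_n$-invariant. By uniqueness and $G_n$-equivariance, $\cD_\omega W(f)=c\,W(f\phi_\omega)$ with a constant $c$.

Take $\omega=e_a\wedge\dots\wedge e_1$. Then $\phi_\omega=1$ on $N_n$, so $W(f\phi_\omega)(1_n)=W(f)(1_n)$. On the other hand, the invariance of $Q$ shows that $\sum_J\langle\eta_a,e_J\rangle u_{J,\omega}$ has height $a(n-a)$. Lemma~\ref{lem:height} and \eqref{eq:symbolD} give
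\[
(\cD_\omega W(f))(1_n)=\langle\eta_a,S^{n-a}\omega\rangle W(f)(1_n)=W(f)(1_n).
\]
Hence $c=1$.
\end{proof}

\section{Whittaker functions at the minimal $K$-types}\label{sec:min}

Choose a sign $\pm$. We attach one or two pairs to each factor of $\sigma$:
\begin{equation}\label{eq:data}
\begin{array}{lll}
F=\bC,&\chi_{(\nu,d)}:&\bigl(d,\ \nu-\tfrac d2\bigr),\\[1mm]
F=\bR,&\chi_{(\nu,d)}:&(\pm d,\ \nu\mp d),\\[1mm]
F=\bR,&D_{(\nu,\kappa)}:&\bigl(\pm\kappa,\ \nu\mp\tfrac{\kappa+1}2\bigr),\quad\bigl(0,\ \nu\mp\tfrac{\kappa-1}2\bigr).
\end{array}
\end{equation}
List the $n$ pairs as $(\lambda_i,\alpha_i)$, with $\lambda_1\geq\dots\geq\lambda_n$. We assume $\pm\lambda_i\geq0$ for all $i$. This is automatic for $F=\bR$, and is achieved by a twist for $F=\bC$. Fix an integer $\ell\geq\max_i|\lambda_i|$. For the sign $+$, put
\[
a_q=\#\{i\mid\lambda_i\geq q\},\qquad\bV=\bigotimes_{q=1}^\ell\Lambda^{a_q}V_n,\qquad\phi_{\otimes\omega_q}=\prod_q\phi_{\omega_q}.
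\]
For the sign $-$, put
\[
b_q=\#\{i\mid-\lambda_i\geq q\},\quad\bV=\bigotimes_{q=1}^\ell(\Lambda^{n-b_q}V_n\otimes{\det}^{-1}),\quad\phi_{\otimes\omega_q}={\det}^{-\ell}\prod_q\phi_{\omega_q}.
\]
In both cases $f_\alpha\phi_\omega\in I(\lambda,\alpha)$ for $\omega\in\bV$, and the functions $\phi_\omega$ form the irreducible algebraic representation $E_\lambda$ of highest weight $\lambda$. We define a $K_n$-homomorphism $\varphi_\sigma$ on $\bV$ by $\varphi_\sigma(\omega)=\mathbf c(\alpha)W(f_\alpha\phi_\omega)$. By Proposition~\ref{prop:shift},
\begin{equation}\label{eq:min}
\varphi_\sigma(\omega_1\otimes\dots\otimes\omega_\ell)=
\begin{cases}
\cD_{\omega_1}\cdots\cD_{\omega_\ell}W_\alpha&\text{for the sign }+,\\
{\det}^{-\ell}\,\cD_{\omega_1}\cdots\cD_{\omega_\ell}W_\alpha&\text{for the sign }-,
\end{cases}
\end{equation}
where each operator is formed with the parameter $p$ of the principal series on which it acts. Hence $\varphi_\sigma$ is entire in $\nu$, and \eqref{eq:min} defines it at the poles of $\mathbf c(\alpha)$ as well.

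\begin{prop}\label{prop:min}
The space $\Hom_{K_n}(E_\lambda,\Pi_\sigma)$ is one dimensional, and the image of a non-zero element is the minimal $K_n$-type $\tau$ of $\Pi_\sigma$. If $\Pi_\sigma$ is standard, then $\varphi_\sigma$ is the composite of the surjection $\bV\to E_\lambda\to\tau$, which is independent of $\nu$, with a $K_n$-homomorphism $\tau\to\Wh(\Pi_\sigma,\psi_\varepsilon)$.
\end{prop}
\begin{proof}
By Frobenius reciprocity, the space in question is $\Hom_{K_n\cap M}(E_\lambda,\sigma)$. If $F=\bC$, it is dual to an extremal weight space of $E_\lambda$, and $\tau=E_\lambda$.

Let $F=\bR$. The representations $E_\lambda$ for the two signs are dual, hence isomorphic as $O(n)$-modules, so we take the sign $+$. Let $k_i$ be the discrete parameter ($d$ or $\kappa$) of $\sigma_i$. An irreducible polynomial representation of the $i$-th block, of degree $\leq k_i$, shares a type for the orthogonal group with $\sigma_i$ only if it is $\mathrm{Sym}^{k_i}$, and then the space of homomorphisms is a line. Since $E_\lambda$ has degree $\sum k_i$, the required dimension is the multiplicity of $\boxtimes_i\mathrm{Sym}^{k_i}$ in $E_\lambda|_M$. This is $1$, because the highest weight of $\boxtimes_i\mathrm{Sym}^{k_i}$ is a permutation of $\lambda$. Thus the image $\tau$ is irreducible and occurs once in $\Pi_\sigma$. The same count shows that $\tau$ does not occur in tensors of smaller degree. It is therefore the traceless part of $E_\lambda$, that is, the $O(n)$-type with partition $\lambda$. This is the minimal $K_n$-type (see \cite{Vo}).

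Now suppose $2(\nu_i-\nu_j)\notin\bZ$ for $i\neq j$. Then $\mathbf c(\alpha)$ is finite. Adjacent characters of $I(\lambda,\alpha)$ that come from different factors of $\sigma$ induce an irreducible representation of $G_2$, so they may be exchanged. The two characters that come from $D_{(\nu_i,\kappa)}$ occur in the order in which their quotient is $t^\kappa|t|^{-1}$. In that order they induce a representation with quotient $D_{(\nu_i,\kappa)}$. Hence $\Pi_\sigma$ is a quotient of $I(\lambda,\alpha)$. By the uniqueness of Whittaker functionals, $\varphi_\sigma$ takes values in $\Wh(\Pi_\sigma,\psi_\varepsilon)$.

Fix a non-zero element of $\Hom_{K_n}(E_\lambda,\Pi_\sigma)$ in the compact picture, independent of $\nu$. Composing it with $\bV\to E_\lambda$ and $f\mapsto W(f)$, we get an entire family $\varphi^\circ_\sigma$. We have just seen that
\[
\varphi_\sigma(\omega)(g)\,\varphi_\sigma^\circ(\omega')(g')=\varphi_\sigma^\circ(\omega)(g)\,\varphi_\sigma(\omega')(g')
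\]
for generic $\nu$, and hence this holds for all $\nu$. If $\Pi_\sigma$ is standard, then $\varphi_\sigma^\circ\neq0$, so $\varphi_\sigma$ is a multiple of $\varphi_\sigma^\circ$.
\end{proof}

The non-vanishing of $\varphi_\sigma$ will come out of the evaluation of the zeta integrals.

\part{Archimedean zeta integrals for $GL(n+1)\times GL(n)$}\label{part:2}

\section{Preliminaries}

\subsection{The aim of Part \ref{part:2}}
Let $\Pi=\Pi_\sigma$ and $\Pi'=\Pi_{\sigma'}$ be standard representations of $G_{n+1}$ and $G_n$. For $h\in G_n$ put $\hat h=\diag(h,1)$, and regard $V_n$ as a subspace of $V_{n+1}$ accordingly. We wish to evaluate
\[
Z(s,W,W')=\int_{N_n\backslash G_n}W(\hat h)W'(h)|\det h|_F^{s-\frac12}\,d\dot h
\]
for $W\in\Wh(\Pi,\psi_\varepsilon)$ and $W'\in\Wh(\Pi',\psi_{-\varepsilon})$. As in \cite{IM}, the measure is
\[
d\dot h=dk\prod_{i=1}^n|y_i|_F^{-i(n-i)}\frac{2c_F\,dy_i}{y_i},\qquad h=yk,\quad y=\diag(y_1\cdots y_n,\dots,y_n),
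\]
where $y_i>0$ and $K_n$ has volume $1$. It is $c_F^n$ times the measure of \cite{HIM}.

We apply \S\ref{sec:min} to $\sigma$ with the sign $+$ and the character $\psi_\varepsilon$, and obtain $\lambda,\alpha,a_q,\bV,\tau$ and $\varphi=\varphi_\sigma$. We apply it to $\sigma'$ with the sign $-$, the character $\psi_{-\varepsilon}$ and the same $\ell$, and obtain $\lambda',\alpha',b_q,\bV',\tau'$ and $\varphi'=\varphi_{\sigma'}$. For $F=\bC$ we first twist $\Pi$ by a power of $\det/|\det|$, and $\Pi'$ by the inverse power, so that $\lambda_i\geq0\geq\lambda'_j$. This changes neither the integrals, the $L$-factor, the orders nor $\gd$. Put
\[
\gd=\sum_{q=1}^\ell\binom{a_q-b_q}2,\qquad
\varrho=\sum_{i,j}(\lambda_i+\lambda_j')_+=\sum_{q=1}^\ell a_q(n-b_q).
\]

We use two known results on zeta integrals. Let $W'_{\alpha'}$ be the class one Whittaker function on $G_n$ for $\psi_{-\varepsilon}$.

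\begin{thm}[{Stade \cite{S1}; see \cite{IM} for both fields}]\label{thm:stade}
For all $\alpha$ and $\alpha'$,
\[
Z(s,W_\alpha,W'_{\alpha'})=L_0(s):=\prod_{i,j}\Gamma_F(s+\alpha_i+\alpha_j').
\]
\end{thm}

\begin{thm}[{Jacquet \cite[\S2]{J2}}]\label{thm:jacquet}
For any two generalized principal series representations, irreducible or not, $Z(s,W,W')$ converges for $\mathrm{Re}(s)\gg0$ and is there a continuous bilinear form on the smooth vectors. The quotient $Z(s,W,W')/L(s,\Pi\times\Pi')$ extends to an entire function.
\end{thm}

\subsection{The local $L$-factors}
The factor $L(s,\Pi\times\Pi')$, defined by the Langlands parameters, is the product of the $L(s,\sigma_i\times\sigma'_j)$. With $t=s+\nu+\nu'$, these are as follows (see \cite{HIM}):
\[
\begin{array}{lll}
F=\bC,&\chi_{(\nu,d)}\times\chi_{(\nu',d')}:&\Gamma_\bC\bigl(t+\tfrac{|d+d'|}2\bigr),\\[1mm]
F=\bR,&\chi_{(\nu,d)}\times\chi_{(\nu',d')}:&\Gamma_\bR(t+|d-d'|),\\[1mm]
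F=\bR,&D_{(\nu,\kappa)}\times\chi_{(\nu',d')}:&\Gamma_\bC\bigl(t+\tfrac{\kappa-1}2\bigr),\\[1mm]
F=\bR,&D_{(\nu,\kappa)}\times D_{(\nu',\kappa')}:&\Gamma_\bC\bigl(t+\tfrac{\kappa+\kappa'-2}2\bigr)\Gamma_\bC\bigl(t+\tfrac{|\kappa-\kappa'|}2\bigr).
\end{array}
\]

\begin{lem}\label{lem:L}
We have
\[
L(s,\Pi\times\Pi')=(2\pi)^{-\varrho}L_0(s)\prod_{i,j}(s+\alpha_i+\alpha_j')_{(\lambda_i+\lambda_j')_+}.
\]
\end{lem}
\begin{proof}
It suffices to treat one factor of $\sigma$ and one of $\sigma'$. Write $\{z\}_m=(2\pi)^{-m}(z)_m$, so that
\[
\{z\}_m\Gamma_\bC(z)=\Gamma_\bC(z+m),\qquad\{z\}_1\Gamma_\bR(z)=\Gamma_\bR(z+2).
\]
By \eqref{eq:data} and $\Gamma_\bR(z)\Gamma_\bR(z+1)=\Gamma_\bC(z)$, the contribution to the right side is
\[
\begin{array}{lll}
\chi\times\chi'\ (F=\bC):&\{z\}_{(d+d')_+}\Gamma_\bC(z),&z=t-\frac{d+d'}2,\\[1mm]
\chi\times\chi'\ (F=\bR):&\{z\}_{(d-d')_+}\Gamma_\bR(z),&z=t-d+d',\\[1mm]
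D\times\chi':&\{z\}_{\kappa-d'}\Gamma_\bC(z),&z=t+d'-\frac{\kappa+1}2,\\[1mm]
\chi\times D':&\{z\}_d\Gamma_\bC(z),&z=t-d+\frac{\kappa'-1}2,\\[1mm]
D\times D':&\{z-1\}_\kappa\Gamma_\bC(z-1)\,\{z\}_{(\kappa-\kappa')_+}\Gamma_\bC(z),&z=t+\frac{\kappa'-\kappa}2.
\end{array}
\]
Each expression agrees with the list above.
\end{proof}

\section{The local zeta integrals for $GL(n+1)\times GL(n)$}\label{sec:test}

We identify the dual of $\Lambda^{n-b}V_n\otimes\det^{-1}$ with $\Lambda^bV_n$ by
\begin{equation}\label{eq:pair}
\theta\wedge\omega'=\langle\theta,\omega'\rangle\,e_n\wedge\dots\wedge e_1.
\end{equation}
Thus $(\bV')^*=\bigotimes_q\Lambda^{b_q}V_n$. Let $\Theta\subset(\bV')^*$ be the irreducible $K_n$-submodule dual to the quotient $\tau'$ of $\bV'$.

For $h\in G_n$, let $x_0,x_1,\dots,x_n$ be the rows of $\hat h$, read from the bottom. In particular $x_0$ is $e:=e_{n+1}^*$. Define $T_{a,b}(h)\colon\Lambda^bV_n\to\Lambda^aV_{n+1}$ by
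\begin{equation}\label{eq:T}
T_{a,b}(h)\theta=
\begin{cases}
\iota(x_1\wedge\dots\wedge x_{b-a})\,\theta&\text{if }a\leq b,\\
{}^t\bar x_{a-b-1}\wedge\dots\wedge{}^t\bar x_0\wedge\theta&\text{if }a>b,
\end{cases}
\end{equation}
where the contraction is normalized by $\langle\xi,\iota(\xi_0)\theta\rangle=\langle\xi_0\wedge\xi,\theta\rangle$. Put $T(h)=\bigotimes_qT_{a_q,b_q}(h)\colon(\bV')^*\to\bV$.

A bottom minor of $h$ of size $c$ is, up to sign, a bottom minor of $\hat h$ of size $c+1$. So in the standard bases each non-zero entry of $T_{a,b}(h)$ has the form $\pm\langle\eta_{b-a+1},\hat he_J\rangle$ if $a\leq b$, and $\pm\overline{\langle\eta_{a-b},\hat he_J\rangle}$ if $a>b$. Replace it by $\pm\sK(e,e_J)$ or $\pm\widetilde\sK(e,e_J)$, respectively. In both cases the order is $\binom{a-b}2$. The tensor product of the resulting matrices, with entries multiplied in the order of $q$, is an element
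\[
\sT\in U^\gd(\g_{n+1})\otimes\Hom((\bV')^*,\bV)
\]
that does not involve $\nu$ or $\nu'$. For $\theta\in(\bV')^*$, write $\sT\theta=\sum_iu_i\otimes\omega_i$ and put
\begin{equation}\label{eq:test}
W_\theta=\sum_iR(u_i)\varphi(\omega_i)\in\Wh(\Pi,\psi_\varepsilon).
\end{equation}
This function has order $\leq\gd$. By Lemma~\ref{lem:minor}, its restriction to $G_n$ is
\[
W_\theta(\hat h)=\varphi(T(h)\theta)(\hat h).
\]

\begin{thm}\label{thm:main}
Let $\Pi$ and $\Pi'$ be standard representations of $G_{n+1}$ and $G_n$.

\noindent(1) For $\theta\in\Theta$ and $\omega'\in\bV'$,
\[
Z(s,W_\theta,\varphi'(\omega'))=\frac{(\varepsilon\sI)^{-\varrho}}{\dim\tau'}\,\langle\theta,\omega'\rangle\,L(s,\Pi\times\Pi').
\]
In particular, $\varphi$ and $\varphi'$ map onto the minimal $K$-types.

\noindent(2) If $W$ and $W'$ have orders $\leq m$ and $\leq m'$, then $Z(s,W,W')/L(s,\Pi\times\Pi')$ is a polynomial of degree $\leq m+m'-\gd$. For fixed $W'\neq0$ of order $0$, every polynomial of degree $\leq m-\gd$ arises from some $W$ of order $\leq m$.
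\end{thm}

\begin{rem}
On diagonal matrices, $T(y)$ is $T(1_n)$ times a monomial. For example, let $n=2$ and $F=\bR$, and let $\Pi$ be of class one. For $\Pi'=D_{(\nu',\kappa')}$ we get $\gd=\kappa'$ and the monomial $y_2^{\kappa'}$. If $\Pi'$ is a class one representation twisted by the sign character, we get $\gd=3$ and $y_1y_2^2$. These are the orders and the monomials found in \cite{HIM}.
\end{rem}

\section{The calculation}

\subsection{A pair of nilpotent matrices}
In $\bC[t]/(t^{n+1})$, put $z_j=(1+t)^{n-j}$ for $0\leq j\leq n$. Let $(f,g)$ be the coefficient of $t^n$ in $fg/z_0$. This is a non-degenerate symmetric form with $(z_0,z_0)=1$, and $z_0^\perp$ consists of the polynomials of degree $<n$. Choosing an orthonormal basis that ends with $z_0$, we identify
\[
V_{n+1}=\bC[t]/(t^{n+1}),\qquad e_{n+1}=z_0,\qquad V_n=\bC z_1\oplus\dots\oplus\bC z_n.
\]
Let $X_0$ be the multiplication by $t$, let $A_0$ be its upper left block of size $n$, and put $X_0'=-A_0-1_n$. These matrices are symmetric, so $(X_0,X_0')\in\gp_{n+1}\times\gp_n$. We have $-X_0'z_j=z_{j-1}$ for $j\geq2$ and $X_0'z_1=0$. Hence both $X_0$ and $X_0'$ are nilpotent.

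The row vector $eX_0^i$ extracts the coefficient of $t^{n-i}$. Let $\gamma_1,\dots,\gamma_n$ be the basis of $V_n^*$ dual to $z_1,\dots,z_n$. Since $z_j$ is monic of degree $n-j$,
\begin{equation}\label{eq:gamma}
(eX_0\wedge\dots\wedge eX_0^c)|_{V_n}=\gamma_1\wedge\dots\wedge\gamma_c,\qquad-\gamma_jX_0'=\gamma_{j+1}\quad(j<n).
\end{equation}
Put
\[
\beta_a=eX_0^{n+1-a}\wedge\dots\wedge eX_0^n,\qquad\zeta_b=z_1\wedge\dots\wedge z_b,
\]
and $\beta=\bigotimes_q\beta_{a_q}\in\bV^*$, $\zeta=\bigotimes_q\zeta_{b_q}\in(\bV')^*$.

\begin{lem}\label{lem:one}
We have $\varpi^\gd\langle\beta,[\sT](X_0)\zeta\rangle=1$.
\end{lem}
\begin{proof}
The symbol $\varpi^\gd[\sT](X)$ is obtained from \eqref{eq:T} by the substitutions $x_j\mapsto eX^j$ and ${}^t\bar x_j\mapsto X^je_{n+1}$. We treat each $(a,b)=(a_q,b_q)$ separately. By \eqref{eq:gamma}, the image of $\zeta_b$ at $X=X_0$ is
\[
\begin{cases}
z_{b-a+1}\wedge\dots\wedge z_b&\text{if }a\leq b,\\
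t^{a-b-1}z_0\wedge\dots\wedge tz_0\wedge z_0\wedge z_1\wedge\dots\wedge z_b&\text{if }a>b.
\end{cases}
\]
In both cases the factors are $(1+t)^{n-b}$ times monic polynomials of degrees $a-1,\dots,1,0$. The form $\beta_a$ is the determinant on $\bC[t]/(t^a)$ with respect to the basis $t^{a-1},\dots,t,1$. Multiplication by $1+t$ has determinant $1$ on this space, so the value is $1$.
\end{proof}

\subsection{Derivatives of the class one Whittaker functions}
Let $\cU=U(\g_{n+1})\otimes U(\g_n)$, filtered by the total order. Its symbols are polynomials in $(X,X')\in\gp_{n+1}\times\gp_n$. Put $w_0=W_\alpha\otimes W'_{\alpha'}$. For $w\in\cU w_0$ we write $w(h)$ for $w(\hat h,h)$, and $Z(s,w)$ for its zeta integral.

\begin{lem}\label{lem:sph}
If $v\in\cU$ has order $\leq d$, then $Z(s,vw_0)/L_0(s)$ is a polynomial of degree $\leq d$, and its coefficient of $s^d$ is
\[
\int_{K_n}[v]_d(kX_0k^{-1},kX_0'k^{-1})\,dk.
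\]
\end{lem}
\begin{proof}
We use induction on $d$. Both $w_0$ and $Z$ are $K_n$-invariant, so after averaging we may assume that $v$ is $K_n$-invariant. Give $s$ the degree $1$, and let $A$ denote the upper left block of $X$. We have three families of relations.
\begin{enumerate}
\item[(i)] The algebras $\gk_{n+1}$ and $\gk_n$ annihilate $w_0$.
\item[(ii)] For each $j\geq1$, there are central elements with symbols $\tr X^j$ and $\tr X'^j$ that annihilate $w_0$.
\item[(iii)] By the invariance of $d\dot h$, the functional $Z(s,\cdot)$ vanishes on the image of $E_{ij}\otimes1+1\otimes E_{ij}+(s-\frac12)\delta_{ij}$ for $i,j\leq n$. The symbols of these elements are the entries of $A+X'+s1_n$.
\end{enumerate}
Let $\mathcal J$ be the homogeneous ideal of $S(\g_{n+1}\oplus\g_n)[s]$ generated by the top degree terms of all these elements.

Modulo (i) and (iii), $[v]$ becomes a $K_n$-invariant polynomial in $s$ and $X=\left(\begin{smallmatrix}A&y\\x&\xi\end{smallmatrix}\right)$. By the first fundamental theorem of invariant theory (see \cite{Pr}), the invariants of $X$ are generated by $\xi$, $\tr A^j$ and $xA^jy$. In view of
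\[
\frac{\det(t-X)}{\det(t-A)}=t-\xi-\sum_{j\geq0}(xA^jy)\,t^{-j-1},
\]
they are also generated by the coefficients of $\det(t-X)$ and $\det(t-A)$. Modulo $\mathcal J$, these two polynomials are $t^{n+1}$ and $(t+s)^n$. Hence the top degree term of $v$ is congruent to $cs^d$ modulo $\mathcal J$, for some $c\in\bC$. Since $\mathcal J$ vanishes at $(X,X',s)=(X_0,X_0',1)$, we have $c=[v](X_0,X_0')$.

Lift this congruence to $\cU[s]$, placing the elements (i) and (ii) on the right and the elements (iii) on the left. We obtain
\[
Z(s,vw_0)=cs^dZ(s,w_0)+\sum_js^jZ(s,v_jw_0),
\]
where $v_j$ has order $\leq d-1-j$. Theorem~\ref{thm:stade} and the induction hypothesis finish the proof.
\end{proof}

\subsection{The degree and the top coefficient}

\begin{prop}\label{prop:lead}
Let $W=R(u)\varphi(\omega)$ and $W'=R(u')\varphi'(\omega')$, where $u\in U^m(\g_{n+1})$ and $u'\in U^{m'}(\g_n)$. Then $Z(s,W,W')/L(s,\Pi\times\Pi')$ is a polynomial of degree $\leq m+m'-\gd$. Its coefficient of $s^{m+m'-\gd}$ is
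\[
\frac{\varpi^\gd}{(\varepsilon\sI)^{\varrho}}\int_{K_n}[u]_m(kX_0k^{-1})\,[u']_{m'}(kX_0'k^{-1})\,\langle\beta,k^{-1}\omega\rangle\langle k\zeta,\omega'\rangle\,dk.
\]
\end{prop}
\begin{proof}
We may assume $\omega=\otimes\omega_q$ and $\omega'=\otimes\omega_q'$. A right derivative of a bottom minor is a linear combination of bottom minors of the same size, and a right derivative of $\det^{-\ell}$ is a multiple of $\det^{-\ell}$. So \eqref{eq:min} and the Leibniz rule give
\[
W(g)=\sum_{J=(J_1,\dots,J_\ell)}\Bigl(\prod_q\langle\eta_{a_q},ge_{J_q}\rangle\Bigr)(R(u_J)W_\alpha)(g),
\]
where $u_J$ has order $\leq m+\sum_qa_q(n+1-a_q)$. Terms in which a minor is differentiated have lower order. Hence, by \eqref{eq:symbolD},
\[
\sum_J[u_J](X)\bigotimes_qe_{J_q}=[u](X)\bigotimes_q(\varpi^{-1}X)^{n+1-a_q}\omega_q.
\]
The function $\det^\ell W'$ has the same form, with minors of sizes $n-b_q$ and with $[u'](X')\bigotimes_q(-\varpi^{-1}X')^{b_q}\omega'_q$ on the right side.

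Now restrict to $G_n$. By Lemma~\ref{lem:minor}, multiplication by a bottom minor of $\hat h$ or of $h$, or by $\overline{\det h}$, is effected by an element of $U(\g_{n+1})$. Making these replacements, we obtain $v,v_0\in\cU$ with
\[
|\det h|^{2\ell}\,W(\hat h)W'(h)=(vw_0)(h),\qquad|\det h|^{2\ell}\,w_0(h)=(v_0w_0)(h).
\]
Therefore
\begin{equation}\label{eq:ratio}
\frac{Z(s,W,W')}{L_0(s)}=\frac{Z(s_1,vw_0)}{Z(s_1,v_0w_0)},\qquad s_1=s-\frac{2\ell}{c_F}.
\end{equation}

Up to a non-zero constant, $[v_0]$ is the $\ell$-th power of the product of $\det(e,eX,\dots,eX^n)$ and $\det(e_{n+1},Xe_{n+1},\dots,X^ne_{n+1})$. It is $K_n$-invariant. It does not vanish at $X_0$, because the $eX_0^i$ are the coordinate functionals and $z_0$ is a unit. In the quotient $[v]/[v_0]$, the factors coming from $\overline{\det h}$ cancel. By \eqref{eq:gamma} and \eqref{eq:pair}, the value of this quotient at $(X_0,X_0')$ is $[u](X_0)[u'](X_0')$ times the product over $q$ of
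\begin{equation}\label{eq:f1}
\varpi^{-\binom a2}\bigl\langle e\wedge\dots\wedge eX_0^{a-1},(\varpi^{-1}X_0)^{n+1-a}\omega_q\bigr\rangle=\varpi^{-an+\binom a2}\langle\beta_a,\omega_q\rangle
\end{equation}
and
\begin{equation}\label{eq:f2}
\frac{\varpi^{-\binom{n-b+1}2}\langle\gamma_1\wedge\dots\wedge\gamma_{n-b},(-\varpi^{-1}X_0')^b\omega_q'\rangle}
{\varpi^{-\binom{n+1}2}\langle\gamma_1\wedge\dots\wedge\gamma_n,e_n\wedge\dots\wedge e_1\rangle}
=\varpi^{\binom{b+1}2}\langle\zeta_b,\omega_q'\rangle,
\end{equation}
where $(a,b)=(a_q,b_q)$. At the conjugate of $(X_0,X_0')$ by $k\in K_n$, these factors are the same with $k^{-1}\omega$, $k^{-1}\omega'$ in place of $\omega$, $\omega'$.

The degree of each factor in $(X,X')$ is the negative of the exponent of $\varpi$ on its right side, and
\[
an-\binom a2-\binom{b+1}2=a(n-b)-\binom{a-b}2.
\]
The sum of these numbers over $q$ is $\varrho-\gd$. Let $\mathcal I$ be the integral in the statement. Applying Lemma~\ref{lem:sph} to the numerator and the denominator in \eqref{eq:ratio}, we find that $Z(s,W,W')/L_0(s)$ is a rational function of the form
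\[
\varpi^{\gd-\varrho}\,s^{m+m'+\varrho-\gd}\bigl(\mathcal I+O(s^{-1})\bigr)\qquad(s\to\infty).
\]
By Lemma~\ref{lem:L}, $L(s,\Pi\times\Pi')/L_0(s)$ is a polynomial with leading term $(2\pi)^{-\varrho}s^\varrho$. So $Z(s,W,W')/L(s,\Pi\times\Pi')$ is rational, with the asserted behaviour at infinity. It is entire by Theorem~\ref{thm:jacquet}, and is therefore a polynomial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\theta\in(\bV')^*$ and $\omega'\in\bV'$. We have $[\sT](kXk^{-1})=k[\sT](X)k^{-1}$ for $k\in K_n$. Proposition~\ref{prop:lead}, with $m=\gd$ and $m'=0$, gives
\[
\frac{Z(s,W_\theta,\varphi'(\omega'))}{L(s,\Pi\times\Pi')}=(\varepsilon\sI)^{-\varrho}\langle C\theta,\omega'\rangle,\qquad
C\theta=\int_{K_n}\varpi^\gd\langle\beta,[\sT](X_0)k^{-1}\theta\rangle\,k\zeta\,dk.
\]
The operator $C$ commutes with $K_n$. It is the average of the conjugates of an operator of rank one, whose trace is $1$ by Lemma~\ref{lem:one}. Its image lies in $\Theta$, because $\varphi'$ factors through $\tau'$ (Proposition~\ref{prop:min}). By Schur's lemma, $C$ acts on $\Theta$ by $1/\dim\tau'$. This proves the formula in (1). The formula shows that $\varphi$ and $\varphi'$ are non-zero, so their images are the minimal $K$-types.

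The first assertion of (2) now follows from Proposition~\ref{prop:lead}. Finally, $H=E_{11}+\dots+E_{nn}$ acts on $\Pi'$ by a scalar $c'$, and relation (iii) above gives
\[
Z(s,R(H)W,W')=-\bigl(n(s-\tfrac12)+c'\bigr)Z(s,W,W').
\]
Applying polynomials in $H$ to $W_\theta$, we obtain the second assertion. \qed

\appendix

\section{Archimedean zeta integrals for $GL(n)\times GL(m)$ ($m\neq n-1$)}

\subsection{The local zeta integrals for $GL(n)\times GL(n)$}
Let $\Pi$ and $\Pi'$ be standard representations of $G_n$. We attach data to them, with the signs $+$ and $-$, as in Part~\ref{part:2}. For a polynomial $P$ in $x$ and $\bar x$ ($x\in F^n$), put
\[
Z(s,W,W',P)=\int_{N_n\backslash G_n}W(g)W'(g)P(e_n^*g)\exp(-\pi c_F\|e_n^*g\|^2)\,|\det g|_F^s\,d\dot g.
\]
Theorem~\ref{thm:stade} holds for these integrals with $P=1$ \cite{S2,IM}, and so does Theorem~\ref{thm:jacquet} for every $P$ \cite[\S2]{J2}. Lemma~\ref{lem:L} is unchanged. Put
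\[
\gd_1=\sum_q\binom{|a_q-b_q|}2,\qquad\gd_2=\sum_q|a_q-b_q|,\qquad\varrho'=\sum_q(a_q-b_q)_+.
\]

Let $x_1,\dots,x_n$ be the rows of $g$, read from the bottom. Define $T_{a,b}(g)\theta$ to be $\iota(x_1\wedge\dots\wedge x_{b-a})\theta$ if $a\leq b$, and ${}^t\bar x_{a-b}\wedge\dots\wedge{}^t\bar x_1\wedge\theta$ if $a>b$. Form $\sT$ as in \S\ref{sec:test}, now with $\sK(x,e_J)$ and $\widetilde\sK(\bar x,e_J)$ for a variable row $x$. Then $\sT=\sum_PP\,\sT_P$, where $P$ runs over the monomials of degree $\gd_2$ and $\sT_P$ has order $\leq\gd_1$. Define $W_{\theta,P}$ by \eqref{eq:test}, with $\sT_P$ in place of $\sT$.

\begin{thm}
(1) If $W$ and $W'$ have orders $\leq m$ and $\leq m'$, then the quotient $Z(s,W,W',P)/L(s,\Pi\times\Pi')$ is a polynomial of degree at most
\[
m+m'-\gd_1+\tfrac12(\deg P-\gd_2).
\]
(2) Let $\theta\in\Theta$ and $\omega'\in\bV'$. For each monomial $P$ of degree $\gd_2$,
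\[
Z(s,W_{\theta,P},\varphi'(\omega'),P)=c_P\,L(s,\Pi\times\Pi')
\]
with a constant $c_P$ independent of $s$, $\nu$ and $\nu'$, and
\[
\sum_Pc_P=\frac{(\varepsilon\sI)^{\varrho'-\varrho}}{\dim\tau'}\langle\theta,\omega'\rangle.
\]
Hence every non-zero $W'$ in the minimal $K_n$-type belongs to a $K_n$-finite triple with $Z(s,W,W',P)=L(s,\Pi\times\Pi')$.
\end{thm}
\begin{proof}
We first extend Lemma~\ref{lem:sph}. Adjoin the entries of $x$ and $\bar x$ to $\cU$ as central variables of degree $\frac12$, which act by multiplying $P$. In symbols we write a column $y$ for ${}^t\bar x$; it equals ${}^tx$ if $F=\bR$ and is independent of $x$ if $F=\bC$. Relation (iii) is replaced by
\[
Z\bigl(s,(E_{ij}\otimes1+1\otimes E_{ij}+s\delta_{ij}-2\pi x_i\bar x_j)Pw\bigr)=-Z\Bigl(s,x_i\frac{\partial P}{\partial x_j}w\Bigr).
\]
The right side has lower degree. So the relation among symbols is again $A+X'+s1_n=0$, now with $A=X-2\pi yx$. The $K_n$-invariants of $(X,x,y)$ are generated by $\tr X^j$ and $xX^jy$. Since $\det(t-A)/\det(t-X)=1+2\pi x(t-X)^{-1}y$, they are also generated by the coefficients of these two characteristic polynomials. The proof of Lemma~\ref{lem:sph} therefore applies, once we have a common zero of the relations with $s=1$.

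Identify $V_n$ with $\bC[t]/(t^n)$, using an orthonormal basis for the form given by the coefficient of $t^{n-1}$ in $fg/z_0$. Here $z_j=(1+t)^{n-j}$ as before. Take
\[
X_0=t,\qquad y={}^tx=(2\pi)^{-1/2}z_0,\qquad X_0'=-X_0+2\pi yx-1_n.
\]
Then $\sqrt{2\pi}\,xX_0^i$ extracts the coefficient of $t^{n-1-i}$. As before, $-X_0'z_j=z_{j-1}$ for $j\geq2$ and $X_0'z_1=0$, so this is the required zero. Moreover
\[
x\wedge xX_0\wedge\dots\wedge xX_0^{c-1}=(2\pi)^{-c/2}\gamma_1\wedge\dots\wedge\gamma_c.
\]

Now repeat the proof of Proposition~\ref{prop:lead}, using Lemma~\ref{lem:minor} with variable $x$. The symbol $[v_0]$ is non-zero at our point for the same reason as there. The factors \eqref{eq:f1} and \eqref{eq:f2} become
\[
(2\pi)^{-a/2}\varpi^{-an+\binom{a+1}2}\langle\beta_a,\omega_q\rangle,\qquad(2\pi)^{b/2}\varpi^{\binom b2}\langle\zeta_b,\omega_q'\rangle,
\]
where $\beta_a$ is again the determinant on $\bC[t]/(t^a)$. Their degrees are $an-\frac{a^2}2$ and $-\frac{b^2}2$. The sum of these over $q$ is $\varrho-\frac12\sum_q(a_q-b_q)^2=\varrho-\gd_1-\frac12\gd_2$. This gives the bound in (1) for derivatives of $\varphi$ and $\varphi'$, and a top coefficient independent of $\nu$ and $\nu'$. In particular the $c_P$ are constants of the asserted kind.

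With $c=|a-b|$, the $q$-th factor of the symbol of $\sT$ sends $\zeta_b$ to $(2\pi)^{-c/2}\varpi^{-\binom c2}$ times the vector in the proof of Lemma~\ref{lem:one}, on which $\beta_a$ is $1$. The product of the three scalars for this $q$ is $\varpi^{-a(n-b)}(\varepsilon\sI)^{(a-b)_+}$. The trace argument in the proof of Theorem~\ref{thm:main} now gives $\sum_Pc_P$. It follows that $\varphi$ and $\varphi'$ are non-zero, which completes (1), and that some $c_P$ is non-zero whenever $\langle\theta,\omega'\rangle\neq0$.
\end{proof}

\subsection{The local zeta integrals for $GL(n)\times GL(m)$, $m\leq n-2$}
Let $\Pi$ and $\Pi'$ be generalized principal series representations of $G_n$ and $G_m$, with $1\leq m\leq n-2$. For $W\in\Wh(\Pi,\psi_\varepsilon)$ and $W'\in\Wh(\Pi',\psi_{-\varepsilon})$, put
\[
Z(s,W,W')=\int_{N_m\backslash G_m}W(\diag(h,1_{n-m}))W'(h)|\det h|_F^{s-\frac{n-m}2}\,d\dot h.
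\]

\begin{prop}
The quotient $Z(s,W,W')/L(s,\Pi\times\Pi')$ tends to $0$ as $s\to+\infty$ on the real axis. Hence no finite sum of these $K$-finite integrals is a non-zero polynomial multiple of $L(s,\Pi\times\Pi')$.
\end{prop}
\begin{proof}
Write $W=W(f)$ with $f$ a $K_n$-finite vector. Let $\|f\|_j$ be the largest norm, in the Hilbert completion of $\Pi$, of the derivatives of $f$ along at most $j$ members of a fixed basis of $\g_n$. By the continuity of the Whittaker functional, there are $j_0$ and $B$ such that $|W(f_1)(g)|\ll\|g\|^B\|f_1\|_{j_0}$ for all smooth $f_1$, where $\|g\|$ is the largest absolute value of an entry of $g$ or $g^{-1}$. By Harish-Chandra's theorem $f$ is analytic, so $\|f\|_j\leq C^{j+1}j!$ for some $C$ (see \cite{Ne}).

Let $y=\diag(y_1\cdots y_m,\dots,y_m,1,\dots,1)$. Since $(R(E_{i,i+1})^jW)(y)=(\varpi y_i)^jW(y)$ for $i\leq m$, we get $y_i^j|W(y)|\leq C_1^{j+1}j!\,\|y\|^B$. Divide by $(2C_1)^jj!$, sum over $j$, and take the geometric mean over $i$. This gives
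\[
|W(y)|\ll\|y\|^B\exp(-c(y_1+\dots+y_m))
\]
with some $c>0$. By $K_n$-finiteness the same bound holds for $W(yk)$, uniformly in $k$. Since $W'$ has moderate growth, there is $B'$ such that, for large real $s$,
\[
|Z(s,W,W')|\ll\prod_{i=1}^m\int_0^\infty(y_i+y_i^{-1})^{B'}e^{-cy_i}y_i^{ic_Fs}\frac{dy_i}{y_i}.
\]
By Stirling's formula, the logarithm of the right side is $\frac12c_Fm(m+1)\,s\log s+O(s)$, while $\log|L(s,\Pi\times\Pi')|=\frac12c_Fmn\,s\log s+O(s)$. The assertion follows from $n>m+1$.
\end{proof}

\end{document}
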